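\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Dr}{\mathsf{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Gaussian counting statistics for quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

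\begin{document}
\maketitle

\begin{abstract}
We consider the energy, or a conserved charge, that passes a given site of a translation invariant quantum spin chain with finite range interaction in thermal equilibrium. We show that at every positive temperature the results of repeated measurements of this quantity, rescaled diffusively, converge to the values of a Brownian motion. The variance is nonzero exactly when the Drude weight is nonzero. Neither integrability nor decay of correlations in time is assumed. In particular, the heat transfer in the Heisenberg XXZ chain satisfies a nondegenerate central limit theorem for every anisotropy and temperature. The proof rests on a criterion under which a causal family of noncommuting Gaussian variables must be commutative and jointly Gaussian.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns fluctuations of transport in isolated quantum systems. Suppose that the charge in the right half of a long chain is measured at time $0$ and again at time $T$. The law of the difference of the two results is called the \emph{full counting statistics} of the charge transfer, after Levitov and Lesovik \cite{LL}. The basic question is whether it obeys a central limit theorem as $T\to\infty$. The dynamics is unitary and there is no external noise, so the usual sources of independence in time are absent. Rigorous results are available for quasi-free systems, where the generating function is a determinant (\cite{ABGK}, \cite{JOPP}), and there is a central limit theorem for Fermi gases with a weak interaction confined to a bounded region \cite{JPP}.

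For systems that interact throughout space, hydrodynamics predicts Gaussian fluctuations of size $\sqrt T$, with a variance obtained by weighting each ballistic mode by the modulus of its velocity (\cite{MS}, \cite{DS}, \cite{DM}). This has been established for certain classical integrable models by means of their quasi-particles, notably for hard rods by Ferrari, Franceschini, Grevino and Spohn \cite{FFGS} and for the Toda lattice by Aggarwal and Nicoletti \cite{AN}. For general quantum spin chains the closest result is Doyon's hydrodynamic projection theorem \cite{Doy}. It concerns two-point functions, and the scaling limit there is taken as a Banach limit. To our knowledge the limit law of the transfer was not known even for the Heisenberg chain. Gaussian behaviour cannot be taken for granted: there are simple deterministic models in which the transfer, on a scale smaller than $\sqrt T$, has a non-Gaussian limit \cite{KSPPI}.

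Our aim is to prove the Gaussian prediction for all translation invariant chains with finite range interaction. We define \emph{causal fields} (Definition \ref{def:causal}). These are families of operators indexed by space and time which are Gaussian one at a time, have a ballistic covariance, and are independent in opposite spacelike wedges. Theorem \ref{thm:crit} states that every causal field is commutative and jointly Gaussian. We then show that the density fluctuations of a spin chain converge to a causal field, and that the disturbance caused by the measurements disappears in the limit. The outcome is the following (see Sections \ref{sec:chains} and \ref{sec:count} for the precise setting).

\begin{theorem}\label{thm:main}
Consider a translation invariant quantum spin chain with finite range interaction, in the Gibbs state with any inverse temperature $\beta\in[0,\infty)$ and any chemical potential. Let $q$ be the centered density of the energy or of a conserved on-site charge. There is a finite, compactly supported measure $F$ on $\R$ with the following properties.
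\begin{itemize}
\item Let $t_0\le\dots\le t_m$ and $y_0,\dots,y_m\in\R$. Let $Y_k$ be the result of measuring, at time $Tt_k$, the total amount of $q$ to the right of $Ty_k$, the measurements being made in succession on the same system. In the thermodynamic limit, as $T\to\infty$,
\[
T^{-1/2}\,(Y_k-Y_0)_{k=1}^m\ \longrightarrow\ \big(B(t_k,y_k)-B(t_0,y_0)\big)_{k=1}^m
\]
in law, where $B$ is a centered Gaussian field with
\[
\mathbb E\big(B(t,y)-B(t',y')\big)^2=\int|y-y'-v(t-t')|\,dF(v).
\]
\item The second moment $\int v^2\,dF$ equals the Drude weight of $q$.
\end{itemize}
In particular $t\mapsto B(t,0)-B(0,0)$ is a Brownian motion with variance $D=\int|v|\,dF$ per unit time, and $D>0$ if and only if the Drude weight is positive.
\end{theorem}

The limit $B$ is a L\'evy--Chentsov field, as it is for hard rods \cite{FFGS}. For the Heisenberg chain we check that it is nondegenerate.

\begin{corollary}\label{cor:xxz}
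For the energy of the spin-$\frac12$ XXZ chain, $D>0$ for every anisotropy, every $\beta\in[0,\infty)$ and every chemical potential.
\end{corollary}

The theorem does not compute $F$. When the Drude weight vanishes, as is expected for generic chains, it says that the transfer through a fixed site is $o(\sqrt T)$ in probability and gives no information on smaller scales.

\section{Definitions}
This section fixes the setting and collects the known results that we use. The letter $K$ denotes constants which do not depend on $T$ or on the length of the chain, and which may change from line to line.

\subsection{Spin chains, Gibbs states, currents}\label{sec:chains}
Let $\mathfrak A$ be the quasi-local algebra of a chain with a copy of $\C^d$ at each site of $\Z$. The translate of $a\in\mathfrak A$ by $x$ is denoted $a_x$. Fix a self-adjoint $h$ supported in $[0,r]$ and a self-adjoint $n$ supported at $0$ with $[h,n_0+\dots+n_r]=0$. The choice $n=0$ is allowed.

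For a finite interval $I$ let $H_I$ be the sum of those $h_x$ with $[x,x+r]\subset I$, and let $\tau^I_t(a)=e^{itH_I}ae^{-itH_I}$. For $I=[-L,L]$ we write $H$ and $\tau^L$, and we put
\[
N=\sum_{|x|\le L}n_x,\qquad G=\beta H-\mu N,\qquad \rho=e^{-G}/\Tr e^{-G},
\]
where $\beta\ge0$ and $\mu\in\R$ are fixed. Let $\tau_t=\lim_{L\to\infty}\tau_t^L$. We need two classical theorems.

\begin{theorem}[\cite{Ara}, \cite{GN}]\label{thm:araki}
As $L\to\infty$ the states $\Tr(\rho\,\cdot)$ converge on local observables to a translation invariant state $\omega$. It is the unique KMS state for the dynamics generated by $G$, and local observables are entire analytic for this dynamics. There is $\gamma>0$ such that for all local $a$, $b$ supported in $(-\infty,x]$ and $[x+\ell,\infty)$ respectively, $\ell\geq1$,
\begin{equation}\label{eq:clust}
|\omega(ab)-\omega(a)\omega(b)|\le K\|a\|\|b\|e^{-\gamma\ell}.
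\end{equation}
\end{theorem}

\begin{theorem}[\cite{LR}, see also \cite{NSY}]\label{thm:lr}
There are $c_0,\gamma>0$ with the following property. Let $a$ be supported in an interval $I$, let $I_\ell$ be the $\ell$-neighbourhood of $I$, and let $b$ be supported outside $I_\ell$, with $\|a\|,\|b\|\le1$. Then each of
\[
\|[b,\tau^L_t(a)]\|,\qquad \|\tau_t(a)-\tau_t^{I_\ell}(a)\|,\qquad \|\tau^L_t(a)-\tau_t^{I_\ell}(a)\|
\]
is at most $K|I|e^{-\gamma(\ell-c_0|t|)}$, the last one provided that $I_\ell\subset[-L,L]$.
\end{theorem}

We use the same $\gamma$ in both theorems and set $c=2c_0$. The state $\omega$ is $\tau$-invariant, since $\rho$ commutes with $H$. For a local self-adjoint $a$ with $\omega(a)=0$ put
\[
C_a(t,x)=\re\omega\big(a\,\tau_t(a_x)\big).
\]
Theorem \ref{thm:lr} with $\ell=3|x|/4$, together with \eqref{eq:clust}, gives
\begin{equation}\label{eq:cone}
|C_a(t,x)|\le Ke^{-\gamma|x|/4}\qquad\text{for }|x|\ge c|t|.
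\end{equation}

Let $q$ be either $h-\omega(h)$ or $n-\omega(n)$. Let $Q_x=\sum_{x'\ge x}q_{x'}$, the sum running over the terms that fit in $[-L,L]$. For $|x|\le L-2r$ the \emph{current}
\[
j_x=i[H,Q_x]
\]
is a translate of a local observable $j$ that does not depend on $L$. Since $\Tr(\rho j)=0$, we have $\omega(j)=0$. The operator $N$ commutes with $H$ and with every $q_x$. Hence
\begin{equation}\label{eq:cont}
i[G,Q_x]=\beta j_x,\qquad \frac{d}{dt}\tau_t(q_x)=\tau_t(j_x-j_{x+1}).
\end{equation}

\begin{definition}[Drude weight]
The Drude weight of $q$ is
\[
\Dr=\lim_{T\to\infty}\frac1{2T}\int_{-T}^T\sum_{x\in\Z}C_j(t,x)\,dt.
\]
\end{definition}
The limit exists because the integrand is positive definite (Lemma \ref{lem:pd}).

\subsection{Counting statistics}\label{sec:count}
We use von Neumann's model of measurement. Fix a unit vector $\psi\in L^2(\R)$, the initial wave function of the pointer. Write $\zeta=\rho^{1/2}$, and let $\|\cdot\|_{\HS}$ and $\langle a,b\rangle_{\HS}=\Tr(a^*b)$ denote the Hilbert--Schmidt norm and inner product.

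\begin{definition}[Successive measurements]
The results $Y=(Y_0,\dots,Y_m)$ of measuring the Heisenberg observables $A_0,\dots,A_m$ in this order, starting from $\rho$, have at $(u_0,\dots,u_m)\in\R^{m+1}$ the probability density
\[
\|\psi(u_m-A_m)\cdots\psi(u_0-A_0)\,\zeta\|_{\HS}^2 .
\]
\end{definition}

Suppose that $n$ has integer eigenvalue differences and $\psi$ is supported in $(-\frac12,\frac12)$. Then the results of measuring the charge are those of projective measurements, plus errors smaller than $\frac12$. So Theorem \ref{thm:main} covers the usual projective counting statistics of a charge. The energy is read with a fixed resolution, which may be as fine as one wishes.

For $s\in\R^{m+1}$ let $V(s)=e^{-is_mA_m}\cdots e^{-is_0A_0}$. The unitary Fourier transform of the matrix valued function $u\mapsto\psi(u_m-A_m)\cdots\psi(u_0-A_0)\zeta$ is $\prod_k\hat\psi(s_k)\,V(s)\zeta$. By Plancherel's theorem, for $\alpha\in\R^{m+1}$,
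\begin{equation}\label{eq:char}
\mathbb E\,e^{i\alpha\cdot Y}=\int\prod_{k=0}^m\overline{\hat\psi(s_k)}\,\hat\psi(s_k-\alpha_k)\ \langle V(s)\zeta,V(s-\alpha)\zeta\rangle_{\HS}\,ds.
\end{equation}

For a space-time point $z=(t,y)$ put
\[
A_z=\tau^L_{Tt}\big(Q_{\lceil Ty\rceil}\big).
\]
In Theorem \ref{thm:main} we measure $A_k=A_{z_k}$ with $z_k=(t_k,y_k)$.

\paragraph{Thermodynamic limit.} By Theorem \ref{thm:araki} we can choose $L_0(T)\ge2T^2$ such that, for $L\ge L_0(T)$, the restrictions of $\Tr(\rho\,\cdot)$ and $\omega$ to $[-T^2,T^2]$ differ in norm by at most $e^{-T}$. Theorem \ref{thm:main} asserts convergence whenever $T\to\infty$ and $L\ge L_0(T)$.

\subsection{Tracial von Neumann algebras}\label{sec:vn}
Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tr$. We use the spaces $L^p(\cM)$ of affiliated operators, with the H\"older and Minkowski inequalities \cite{Nel}. The \emph{law} of a self-adjoint $A\in L^2(\cM)$ is the probability measure with characteristic function $\tr e^{isA}$. By Duhamel's formula and truncation, for self-adjoint $A,A'\in L^2(\cM)$,
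\begin{equation}\label{eq:lip}
\|e^{iA}-e^{iA'}\|_2\le\|A-A'\|_2 .
\end{equation}
If $\mathcal N$ is a von Neumann subalgebra, then $A$ lies in the closed subspace $L^2(\mathcal N)$ if and only if $e^{isA}\in\mathcal N$ for all $s$.

Subalgebras $\mathcal N_1,\dots,\mathcal N_l$ are \emph{independent} if they commute pairwise and $\tr(b_1\cdots b_l)=\prod_i\tr b_i$ for $b_i\in\mathcal N_i$. Self-adjoint $A_i\in L^2(\mathcal N_i)$ then generate an abelian algebra, in which they are independent random variables in the usual sense.

\section{Gaussianity criterion}\label{sec:crit}
Let $F$ be a finite measure on $[-c,c]$, and let $\cK$ be the real Hilbert space $L^2(\R\times[-c,c],\,dw\,dF(v))$. For a function $g:\R\to\R$ write
\[
g_t(w,v)=g(w+vt).
\]
Test functions $\chi,\eta$ are real elements of $C_c^\infty(\R)$. For $z=(t',y)$ we say that a pair $(t,\chi)$ lies in the \emph{left wedge} at $z$ if $\supp\chi\subset(-\infty,y-c|t-t'|)$. It lies in the \emph{right wedge} at $z$ if $\supp\chi\subset(y+c|t-t'|,\infty)$.

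\begin{definition}[Causal field]\label{def:causal}
A family of self-adjoint elements $\xi(t,\chi)\in L^2(\cM)$, indexed by times and test functions, is a \emph{causal field} with velocity distribution $F$ if:
\begin{itemize}
\item[\textbf{F1.}] the law of each $\xi(t,\chi)$ is centered Gaussian, possibly degenerate;
\item[\textbf{F2.}] $\tr\big(\xi(t,\chi)\xi(s,\eta)\big)=\langle\chi_t,\eta_s\rangle_{\cK}$;
\item[\textbf{F3.}] for every $y\in\R$, the von Neumann algebras $\cM_y^-$ and $\cM_y^+$, generated by the $\xi(t,\chi)$ with $(t,\chi)$ in the left and in the right wedge at $(0,y)$ respectively, are independent.
\end{itemize}
\end{definition}

\begin{remark}
No assumption is made on the joint law of fields at timelike separation beyond their covariance. A priori such fields need not commute.
\end{remark}

\begin{theorem}\label{thm:crit}
Let $\xi$ be a causal field. There is a linear isometry $W$ from $\cK$ into the self-adjoint part of $L^2(\cM)$ such that $W(\chi_t)=\xi(t,\chi)$ and, for all $f,f'\in\cK$,
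\[
e^{iW(f)}e^{iW(f')}=e^{iW(f+f')},\qquad \tr e^{iW(f)}=e^{-\|f\|^2/2}.
\]
\end{theorem}

The proof combines Cram\'er's theorem with the classical argument that a continuous process with independent increments is Gaussian. To produce the independent increments we need the following lemma. It says that the two wedges at any point already determine the field in the timelike region between them.

\begin{lemma}\label{lem:wedge}
Let $z=(t',y)$. The closed span of the $\chi_t$ with $(t,\chi)$ in the left wedge at $z$ consists of all $f\in\cK$ that vanish on $\{w+vt'>y\}$. For the right wedge it consists of all $f$ that vanish on $\{w+vt'<y\}$.
\end{lemma}
\begin{proof}
The measure preserving substitution $w\mapsto w+vt'-y$ reduces the claim to $z=(0,0)$. By symmetry it suffices to treat the left wedge. As $|v|\le c$, every $\chi_t$ from this wedge vanishes for $w>0$.

Conversely, let $f$ be orthogonal to all these $\chi_t$. For $l\ge0$ put
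\[
f_l(w)=\int v^lf(w,v)\,dF(v),
\]
so that $f_l\in L^2(\R)$. If $\supp\chi\subset(-\infty,0)$, then $\langle f,\chi_t\rangle=0$ for all small $t$. Differentiating $l$ times at $t=0$ gives $\int f_l\,\chi^{(l)}\,dw=0$. So $f_l$ agrees with a polynomial on $(-\infty,0)$. Being square integrable, it vanishes there. Polynomials are dense in $L^2(F)$, hence $f=0$ on $\{w<0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
By Lemma \ref{lem:wedge} the span $\cK_0$ of all $\chi_t$ is dense in $\cK$. So \textbf{F2} defines the isometry $W$. By \textbf{F1} and continuity, $\tr W(f)=0$ for all $f$.

For an interval $I=(y,y')$ let $\cM_I=\cM^+_y\cap\cM^-_{y'}$, and let $1_I$ be the indicator of $\{w\in I\}$. By Lemma \ref{lem:wedge}, $W(1_If)$ lies in both $L^2(\cM_y^+)$ and $L^2(\cM^-_{y'})$, hence in $L^2(\cM_I)$. The algebras $\cM_y^-$ increase with $y$ and the algebras $\cM_y^+$ decrease. Applying \textbf{F3} at each division point, we see that the algebras $\cM_I$ of disjoint intervals are independent.

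Let $f=\chi_t$, and let $\mathcal P$ be a partition into intervals of length $\delta$ of an interval $[-R,R]$ outside which $f$ vanishes. Then
\[
W(f)=\sum_{I\in\mathcal P}W(1_If)
\]
is a sum of independent random variables, and it is Gaussian by \textbf{F1}. Cram\'er's theorem \cite{Cra} states that in this situation each summand is Gaussian. The summands are centered and have variance $\|1_If\|^2\le K\delta$. Therefore, for each $p<\infty$,
\begin{equation}\label{eq:small}
\|W(1_If)\|_p\le K_{f,p}\,\delta^{1/2}.
\end{equation}
By Minkowski's inequality, \eqref{eq:small} holds for every $f\in\cK_0$.

Now take $f_1,\dots,f_l\in\cK_0$, put $f=f_1+\dots+f_l$, and choose $R$ so that all $f_k$ vanish for $|w|>R$. For $I\in\mathcal P$ consider
\[
\phi_I(s)=\tr\big(e^{isW(1_If_1)}\cdots e^{isW(1_If_l)}\big).
\]
We have $\phi_I'(0)=0$. Because $\tr$ is a trace, $\phi_I''(0)=-\|1_If\|^2$. By H\"older's inequality and \eqref{eq:small}, $|\phi_I'''|\le K\delta^{3/2}$. By independence,
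\[
\tr\big(e^{iW(f_1)}\cdots e^{iW(f_l)}\big)=\prod_{I\in\mathcal P}\phi_I(1)=\prod_{I\in\mathcal P}\Big(1-\tfrac12\|1_If\|^2+O(\delta^{3/2})\Big).
\]
There are $2R/\delta$ factors, and $\|1_If\|^2=O(\delta)$. Letting $\delta\to0$ we obtain
\begin{equation}\label{eq:weyl}
\tr\big(e^{iW(f_1)}\cdots e^{iW(f_l)}\big)=e^{-\|f_1+\dots+f_l\|^2/2}.
\end{equation}
By \eqref{eq:lip} this extends to all $f_1,\dots,f_l\in\cK$. The case $l=1$ is the second assertion. Applied to the triple $(f,f',-f-f')$, the identity \eqref{eq:weyl} shows that the unitary $e^{iW(f)}e^{iW(f')}e^{-iW(f+f')}$ has trace $1$. It is therefore the identity, since $\tr$ is faithful.
\end{proof}

\section{Correlations on the Euler scale}\label{sec:euler}
In this section we construct the measure $F$. For $a\in\{q,j\}$ and real $t,\kappa$ let
\[
\Phi^a_T(t,\kappa)=\sum_{x\in\Z}e^{-i\kappa x/T}\,C_a(Tt,x).
\]

\begin{proposition}\label{pro:euler}
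There is a finite measure $F$ on $[-c,c]$ such that for all real $t,\kappa$,
\[
\lim_{T\to\infty}\Phi^q_T(t,\kappa)=\int e^{-i\kappa vt}\,dF(v).
\]
Moreover $\int v^2\,dF=\Dr$.
\end{proposition}

The idea is to shear space-time. Summing the correlations along a tilted, but still spacelike, line gives a positive definite function of time, which therefore has a mean. These means, for all small tilts, determine the scaling limit. A related phenomenon is the existence of directional derivatives at boundary points for Pick functions of two variables \cite{AMY}.

\begin{lemma}\label{lem:pd}
For $|u|<1/c$ and $\kappa\in\R$ the function $s\mapsto\sum_xe^{-i\kappa x}C_a(s+ux,x)$ is continuous and positive definite.
\end{lemma}
\begin{proof}
By \eqref{eq:cone} the series converges absolutely and locally uniformly in $s$. The function $C_a$ is positive definite on the group $\R\times\Z$, being the real part of a diagonal matrix coefficient of a unitary representation. So for every $M$ the function
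\[
s\mapsto\frac1M\sum_{x,x'=1}^Me^{-i\kappa(x-x')}\,C_a\big(s+u(x-x'),\,x-x'\big)
\]
is positive definite. It converges to the function in the statement as $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:euler}]
By Lemma \ref{lem:pd} with $u=0$, the function $\Phi_T^a(\cdot,\kappa)$ is positive definite. Hence $|\Phi^a_T(t,\kappa)|\le\Phi^a_T(0,\kappa)\le K$.

Let $\Psi^a_T(t,\kappa)$ be the part of the sum defining $\Phi_T^a$ with $|x|\le cT|t|$. By \eqref{eq:cone}, the difference $\Phi^a_T-\Psi^a_T$ is uniformly bounded for real $\kappa$, and it tends to $0$ for each $t\ne0$. As a function of $\kappa$, $\Psi_T^a$ is entire of exponential type at most $c|t|$. By the Phragm\'en--Lindel\"of theorem,
\begin{equation}\label{eq:type}
|\Psi^a_T(t,\kappa)|\le Ke^{c|t||\im\kappa|}\qquad(\kappa\in\C).
\end{equation}

By \eqref{eq:cont} and the invariance of $\omega$,
\[
\partial_t^2C_q(t,x)=C_j(t,x+1)+C_j(t,x-1)-2C_j(t,x).
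\]
Integrating twice and summing over $x$ we get, for $t>0$ and real $\kappa$,
\begin{equation}\label{eq:sumrule}
2\Phi_T^q(0,\kappa)-2\re\Phi^q_T(t,\kappa)=T^2|1-e^{i\kappa/T}|^2\int_{-t}^t(t-|s|)\,\Phi_T^j(s,\kappa)\,ds\le K\kappa^2t^2 .
\end{equation}
Every positive definite function $\phi$ satisfies $|\phi(s+t)-\phi(s)|^2\le2\phi(0)(\phi(0)-\re\phi(t))$. So for fixed real $\kappa$ the functions $\Phi^q_T(\cdot,\kappa)$ are equicontinuous.

Take any sequence $T\to\infty$. By \eqref{eq:type} and Montel's theorem, along a subsequence $\Psi^q_T(t,\cdot)$ converges for all rational $t>0$. By equicontinuity it then converges for all $t>0$ and real $\kappa$, and by Vitali's theorem for all complex $\kappa$. The limit $\Phi(t,\kappa)$ is entire in $\kappa$ and satisfies \eqref{eq:type}. Again by Vitali's theorem, it is continuous in $t$.

We show that $\Phi$ does not depend on the subsequence. Let $b\in\R$, $p>c|b|$ and $u=b/p$. Then
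\[
\int_0^\infty e^{-pt}\,\Psi^q_T(t,ib)\,dt=\frac1T\sum_x\int_{t\ge|x|/c}e^{-p(t-ux)/T}\,C_q(t,x)\,dt .
\]
Since $|u|<1/c$, the cone $\{t\ge|x|/c\}$ is contained in the half-plane $\{t\ge ux\}$. The rest of this half-plane lies in $\{|x|\ge c|t|\}$, where $C_q$ is integrable by \eqref{eq:cone}. So we may integrate over the half-plane at the cost of an error $O(1/T)$. Substitute $s=t-ux$. By Lemma \ref{lem:pd} and Bochner's theorem,
\[
\sum_xC_q(s+ux,x)=\int e^{i\nu s}\,dm_u(\nu)
\]
for a finite measure $m_u$. Therefore
\[
\int_0^\infty e^{-pt}\,\Psi^q_T(t,ib)\,dt=\int\frac{dm_u(\nu)}{p-iT\nu}+O(1/T)\ \longrightarrow\ \frac{m_u(\{0\})}p .
\]
By \eqref{eq:type} and dominated convergence, the Laplace transform of $\Phi(\cdot,ib)$ at every $p>c|b|$ equals $m_{b/p}(\{0\})/p$. This determines $\Phi(t,ib)$ for all real $b$, and hence determines $\Phi$. So the full limit $T\to\infty$ exists.

Put $\phi=\Phi(1,\cdot)$. The identity $\Psi^q_T(t,\kappa)=\Psi^q_{Tt}(1,\kappa t)$ shows that $\Phi^q_T(t,\kappa)\to\phi(\kappa t)$ for $t>0$ and real $\kappa$. Since $\Phi_T^q(\cdot,\kappa)$ is positive definite and $C_q$ is real,
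\[
\Phi^q_T(-t,\kappa)=\overline{\Phi^q_T(t,\kappa)}=\Phi^q_T(t,-\kappa).
\]
So the same limit holds for $t<0$, and by equicontinuity for $t=0$. Thus $\phi$ is continuous and positive definite, and $\phi(s)=\int e^{-ivs}\,dF(v)$ for a finite measure $F$. By \eqref{eq:type} and the Paley--Wiener theorem, $F$ is supported in $[-c,c]$.

It remains to compute the second moment. By \eqref{eq:type} and Cauchy's estimate, $|\Psi_T^j(s,\kappa)-\Psi_T^j(s,0)|\le K|\kappa|$ for $|s|\le1$ and real $\kappa$. Also $\int_{-1}^1(1-|s|)\Phi^j_T(s,0)\,ds\to\Dr$. Letting $T\to\infty$ in \eqref{eq:sumrule} with $t=1$ gives
\[
\int2(1-\cos\kappa v)\,dF(v)=\kappa^2\big(\Dr+O(|\kappa|)\big).
\]
Divide by $\kappa^2$ and let $\kappa\to0$.
\end{proof}

\section{Causal fields from spin chains}\label{sec:field}
In this section and the next we fix a sequence of pairs $(T,L)$ with $T\to\infty$ and $L\ge L_0(T)$, together with a free ultrafilter on its index set. The index is suppressed, and $\lim$ denotes the limit along the ultrafilter. We first build the algebra in which the limit field lives, and then verify Definition \ref{def:causal}.

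\subsection{The limit algebra}
The construction is modelled on Connes' asymptotic centralizer \cite{Con}. Let $\cB$ be the set of norm bounded sequences $b$ of observables on $[-L,L]$ with $\lim\|[\zeta,b]\|_{\HS}=0$. It is a unital $C^*$-algebra. The state $\tr b=\lim\Tr(\rho b)$ is tracial on $\cB$, because $\tr(bb')=\lim\Tr(\zeta b\zeta b')$.

Let $\cM$ be the weak closure of $\cB$ in the GNS representation of $\tr$. Then $\tr$ extends to a faithful normal trace on $\cM$. The image of $b\in\cB$ satisfies
\[
\|b\|_2=\lim\|b\zeta\|_{\HS}=\lim\|\zeta b\|_{\HS}.
\]

A \emph{profile} is a function $g:\R\to\R$ of bounded variation which vanishes near $-\infty$ and is constant near $+\infty$. For a profile $g$ put
\[
X(t,g)=T^{-1/2}\sum_xg(x/T)\,\tau^L_{Tt}(q_x),
\]
summing over the terms that fit in $[-L,L]$. For $z=(t,y)$ we have $T^{-1/2}A_z=X(t,1_{[y,\infty)})$.

\begin{lemma}\label{lem:U}
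The sequence $e^{iX(t,g)}$ belongs to $\cB$. Its image $U(t,g)\in\cM$ satisfies:
\begin{itemize}
\item[$(i)$] $U(t,g+\tilde g)=U(t,g)\,U(t,\tilde g)$;
\item[$(ii)$] $\|U(t,g)-U(t,\tilde g)\|_2\le K\|g-\tilde g\|_{L^2(\R)}$ if $g-\tilde g$ has compact support;
\item[$(iii)$] $\|U(t,g)-U(s,g)\|_2\le K|t-s|\,\|g'\|_{L^2(\R)}$ if $g$ is smooth.
\end{itemize}
The constants in $(ii)$ and $(iii)$ do not depend on the profiles.
\end{lemma}
\begin{proof}
Write $g(x/T)=g^x$ and $\nabla g^x=g^x-g^{x-1}$. Summation by parts gives $X(0,g)=T^{-1/2}\sum_x\nabla g^x\,Q_x$, and only sites $|x|=O(T)$ contribute. Hence
\begin{equation}\label{eq:HX}
i[H,X(0,g)]=T^{-1/2}\sum_x\nabla g^x\,j_x .
\end{equation}
Since $g$ has bounded variation, and $N$ commutes with $X(t,g)$,
\begin{equation}\label{eq:GX}
\|[H,X(t,g)]\|+\|[G,X(t,g)]\|=O(T^{-1/2}).
\end{equation}

For any matrix $A$ we have $[\zeta,A]=-\int_0^{1/2}\rho^s[G,A]\rho^{1/2-s}\,ds$. So H\"older's inequality for Schatten norms gives $\|[\zeta,A]\|_{\HS}\le\frac12\|[G,A]\|$. For self-adjoint $A,A'$, Duhamel's formula gives
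\[
\|e^{iA}\zeta-\zeta e^{iA'}\|_{\HS}\le\|A\zeta-\zeta A'\|_{\HS}.
\]
With \eqref{eq:GX}, these two bounds show that $e^{iX(t,g)}\in\cB$, and that
\begin{equation}\label{eq:UX}
\|U(t,g)-U(s,\tilde g)\|_2\le\lim\big\|\big(X(t,g)-X(s,\tilde g)\big)\zeta\big\|_{\HS}.
\end{equation}

By antisymmetry of the commutator,
\[
[X(0,g),X(0,\tilde g)]=\frac1{2T}\sum_{|x-x'|\le r}\big(g^x\tilde g^{x'}-g^{x'}\tilde g^x\big)[q_x,q_{x'}],
\]
which has norm $O(1/T)$ by bounded variation. Since $\|e^{i(A+A')}-e^{iA}e^{iA'}\|\le\|[A,A']\|$, this proves $(i)$.

For $a\in\{q,j\}$ and finitely many real numbers $\lambda_x$, the bound \eqref{eq:cone} gives $\omega\big((\sum\lambda_xa_x)^2\big)\le K\sum\lambda_x^2$. The state $\rho$ is $\tau^L$-invariant, and it agrees with $\omega$ on $[-T^2,T^2]$ up to $e^{-T}$. So $(ii)$ follows from \eqref{eq:UX}. In the same way, by \eqref{eq:HX}, the right side of \eqref{eq:UX} with $\tilde g=g$ smooth is at most
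\[
K\lim\,T|t-s|\cdot T^{-1/2}\Big(\sum_x|\nabla g^x|^2\Big)^{1/2}=K|t-s|\,\|g'\|_{L^2(\R)}.
\]
This proves $(iii)$.
\end{proof}

\subsection{The limit field}
From now on $F$ is the measure of Proposition \ref{pro:euler}.

\begin{lemma}\label{lem:cov}
For test functions $\chi,\eta$ we have $\re\Tr\big(\rho\,X(s,\eta)X(t,\chi)\big)\to\langle\chi_t,\eta_s\rangle_{\cK}$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:lr} and the choice of $L_0$, we may replace $\tau^L$ by $\tau$ and $\rho$ by $\omega$. Let $\hat\chi_T(\kappa)=T^{-1}\sum_x\chi(x/T)e^{-i\kappa x/T}$. By Fourier inversion the resulting expression equals
\[
\frac1{2\pi}\int_{-\pi T}^{\pi T}\Phi_T^q(t-s,\kappa)\,\overline{\hat\chi_T(\kappa)}\,\hat\eta_T(\kappa)\,d\kappa .
\]
On this range $|\hat\chi_T(\kappa)|\le K/(1+|\kappa|)$, and $\hat\chi_T(\kappa)\to\int\chi(w)e^{-i\kappa w}\,dw$. The same holds for $\eta$. The claim follows from Proposition \ref{pro:euler}, dominated convergence and Plancherel's theorem.
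\end{proof}

The next lemma is a version of the static quantum central limit theorem (compare \cite{GVV}). We include the standard block argument.

\begin{lemma}\label{lem:clt}
For a test function $\chi$, the law of $X(t,\chi)$ in the state $\rho$ converges to the centered Gaussian law with variance $\|\chi_t\|^2_{\cK}$.
\end{lemma}
\begin{proof}
By invariance we may take $t=0$, and then replace $\rho$ by $\omega$. Split the sum into $O(T^{1/3})$ blocks of length $\lfloor T^{2/3}\rfloor$, separated by gaps of length $\lfloor T^{1/10}\rfloor$. Dropping the gaps changes $X(0,\chi)$ by $O(T^{-1/15})$ in operator norm. The block sums commute, and by \eqref{eq:clust} their joint characteristic function factorizes up to $o(1)$. By \eqref{eq:clust} and Lemma \ref{lem:cov}, the sum of their variances tends to $\|\chi_0\|^2_{\cK}$.

For four sites, let $\ell$ be the larger of the distances from the leftmost and from the rightmost of them to the other three. Then $|\omega(q_{x_1}q_{x_2}q_{x_3}q_{x_4})|\le Ke^{-\gamma\ell}$ by \eqref{eq:clust}. So each block sum has fourth moment $O(T^{4/3}/T^2)$, and these moments add up to $O(T^{-1/3})$. Lyapunov's central limit theorem applies.
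\end{proof}

\begin{proposition}\label{pro:field}
There is a causal field $\xi$ in $L^2(\cM)$ with velocity distribution $F$ such that $U(t,\chi)=e^{i\xi(t,\chi)}$ for all $t$ and all test functions $\chi$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:U}, $\lambda\mapsto U(t,\lambda\chi)$ is a strongly continuous unitary group in $\cM$. Let $\xi(t,\chi)$ be its generator. Lemma \ref{lem:clt} gives \textbf{F1}.

For \textbf{F2} write $X=X(t,\chi)$, $\xi=\xi(t,\chi)$ and $e_\lambda(u)=(e^{i\lambda u}-1)/(i\lambda)$. The sequence $e_\lambda(X)$ lies in $\cB$ and has image $e_\lambda(\xi)$. By Lemmas \ref{lem:cov} and \ref{lem:clt}, the law of $X$ converges to that of $\xi$ together with its second moment. Hence
\[
\lim\big\|\big(e_\lambda(X)-X\big)\zeta\big\|_{\HS}=\|e_\lambda(\xi)-\xi\|_2,
\]
which tends to $0$ as $\lambda\to0$. It follows that
\[
\tr\big(\xi(s,\eta)\xi(t,\chi)\big)=\lim\,\langle X(s,\eta)\zeta,X(t,\chi)\zeta\rangle_{\HS}.
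\]
The left side is real, so \textbf{F2} follows from Lemma \ref{lem:cov}.

For \textbf{F3}, let $b^-$ and $b^+$ be finite products of unitaries $e^{iX(t,\chi)}$ with $(t,\chi)$ in the left and in the right wedge at $(0,y)$ respectively. By Theorem \ref{thm:lr} there is $\delta>0$ such that $b^-$ and $b^+$ are within $o(1)$ in norm of contractions supported in $[-T^2,T(y-\delta)]$ and in $[T(y+\delta),T^2]$. So their images in $\cM$ commute, and $\tr(b^-b^+)=\tr(b^-)\tr(b^+)$ by \eqref{eq:clust}. The spans of such products are weakly dense $*$-subalgebras of $\cM_y^-$ and $\cM_y^+$. So \textbf{F3} follows by linearity and normality of $\tr$.
\end{proof}

Let $W$ be the isometry that Theorem \ref{thm:crit} associates with this field. Approximating by test functions and using Lemma \ref{lem:U}$(ii)$ and \eqref{eq:lip}, we obtain
\begin{equation}\label{eq:UW}
U(t,g)=e^{iW(g_t)}\qquad\text{for every compactly supported profile }g.
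\end{equation}

\section{Half-line charges and measurements}\label{sec:meas}
We now pass from test functions to the observables $A_z$, and show that measuring them does not disturb the limit field. For $z=(t,y)$ and $\lambda\in\R$ let
\[
U_z(\lambda)=U\big(t,\lambda1_{[y,\infty)}\big),\qquad f_z(w,v)=1_{[y,\infty)}(w+vt).
\]
Thus $U_z(\lambda)$ is the image of $e^{i\lambda A_z/\sqrt T}$. For $z'=(t',y')$ the difference $f_z-f_{z'}$ lies in $\cK$, and
\begin{equation}\label{eq:dist}
\|f_z-f_{z'}\|^2=\int|y-y'-v(t-t')|\,dF(v).
\end{equation}

Call the sequences $e^{iX(s,\chi)}$, with $(s,\chi)$ in one of the two wedges at $z$, the \emph{wedge unitaries} at $z$. By Lemma \ref{lem:wedge}, Theorem \ref{thm:crit} and \eqref{eq:lip}:
\begin{equation}\label{eq:gen}
\text{every }e^{iW(f)}\text{ is a }\|\cdot\|_2\text{-limit of finite products of wedge unitaries at }z.
\end{equation}

\begin{lemma}\label{lem:comm}
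If $(s,\chi)$ lies in a wedge at $z$, then $\|[A_z,X(s,\chi)]\|\to0$.
\end{lemma}
\begin{proof}
After a time shift we may assume that $z=(0,y)$. In the left wedge, Theorem \ref{thm:lr} shows that $\sum_{x\ge Ty}\|[q_x,X(s,\chi)]\|$ is exponentially small in $T$, which gives the claim.

In the right wedge the same holds for the sum over $x<Ty$. So we may replace $A_z$ by the sum of all $q_x$, which is $H$ or $N$ up to a constant. The claim follows from \eqref{eq:GX} and from $[N,X(s,\chi)]=0$.
\end{proof}

\begin{lemma}\label{lem:half}
The unitary $U_z(\lambda)$ commutes with every $e^{iW(f)}$, and for all $z,z'$,
\[
U_z(\lambda)=e^{i\lambda W(f_z-f_{z'})}\,U_{z'}(\lambda).
\]
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{lem:comm} and \eqref{eq:gen}.

For the second, write $z=(t,y)$ and $z'=(t',y')$. Fix a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and let $\theta$ be its dilation by a large factor $R$. By Lemma \ref{lem:U}$(i)$ and \eqref{eq:UW},
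\[
U_z(\lambda)U_{z'}(\lambda)^*=e^{i\lambda W(f_z-\theta_t)}\,U(t,\lambda\theta)\,U(t',\lambda\theta)^*\,e^{-i\lambda W(f_{z'}-\theta_{t'})}.
\]
By Lemma \ref{lem:U}$(iii)$ the product of the two middle factors is within $O(R^{-1/2})$ of the identity in $\|\cdot\|_2$. Also $\|\theta_t-\theta_{t'}\|_{\cK}=O(R^{-1/2})$. Now use Theorem \ref{thm:crit} and \eqref{eq:lip}, and let $R\to\infty$.
\end{proof}

By \eqref{eq:char}, a measurement acts on the system through the unitaries $e^{-isA_z}$ with $s$ of order $1$. These are not small perturbations. The next proposition shows that nevertheless they have no effect on the scale $\sqrt T$, at any later time.

\begin{proposition}\label{pro:kick}
Let $V$ be a product of finitely many unitaries $e^{-is_kA_{z_k}}$, with $s_k$ and $z_k$ fixed. Let $u$ be a sequence of the form $e^{iX(t,\chi)}$, with $\chi$ a test function, or of the form $e^{i\lambda A_z/\sqrt T}$. Then
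\[
\lim\|u\,V\zeta-V\zeta\,u\|_{\HS}=0 .
\]
\end{proposition}
\begin{proof}
Let $\cB_V$ be the set of $b\in\cB$ with $\lim\|bV\zeta-V\zeta b\|_{\HS}=0$. It is an algebra. We first show that a contraction in $\cB$ which can be approximated in $\|\cdot\|_2$ by contractions from $\cB_V$ belongs to $\cB_V$.

By \eqref{eq:cont}, and since $G$ commutes with $H$, the relative entropy of $V\rho V^*$ with respect to $\rho$ is
\[
\Tr\rho\,(V^*GV-G)\le\|[G,V]\|\le S:=\beta\|j\|\sum_k|s_k| .
\]
Let $e$ be a contraction, and put $p=\|e\zeta\|^2_{\HS}$ and $p'=\|eV\zeta\|^2_{\HS}$. These are the probabilities of the first outcome of the measurement $\{e^*e,\,1-e^*e\}$ in the states $\rho$ and $V\rho V^*$. Relative entropy does not increase under measurement, so
\[
p'\log(1/p)\le S+\log2 .
\]
In addition $\|V\zeta e\|_{\HS}=\|\zeta e\|_{\HS}$. So for a contraction $e\in\cB$, both $\lim\|eV\zeta\|_{\HS}$ and $\lim\|V\zeta e\|_{\HS}$ are small when $\|e\|_2$ is small. Taking for $e$ half the difference of two contractions proves the approximation property.

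We now use induction on the number of factors of $V$. For $V=1$ the claim is part of Lemma \ref{lem:U}. Suppose that it holds for $V$, and let $V'=e^{-isA_{z'}}V$. Let $u$ be a wedge unitary at $z'$, or let $u=e^{i\lambda A_{z'}/\sqrt T}$. Then $u$ commutes with $e^{-isA_{z'}}$ up to $o(1)$ in norm, by Lemma \ref{lem:comm} in the first case and exactly in the second. By the inductive hypothesis, $u\in\cB_{V'}$.

By \eqref{eq:gen} and Lemma \ref{lem:half}, every $u$ as in the statement is a $\|\cdot\|_2$-limit of finite products of these special unitaries. By the approximation property for $V'$, it belongs to $\cB_{V'}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
The measure $F$ and the identity $\int v^2\,dF=\Dr$ are provided by Proposition \ref{pro:euler}. It remains to prove the convergence in law.

Fix a sequence $(T,L)$ with $T\to\infty$ and $L\ge L_0(T)$. Let $\lambda_0,\dots,\lambda_m$ be real numbers with sum zero, and put
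\[
\alpha_k=\lambda_k/\sqrt T,\qquad u_k=e^{i\alpha_kA_{z_k}},\qquad f=\sum_{k=1}^m\lambda_k(f_{z_k}-f_{z_0}).
\]
Fix $s\in\R^{m+1}$ and a free ultrafilter. In the notation of \eqref{eq:char},
\[
V(s-\alpha)=e^{-is_mA_{z_m}}u_m\cdots e^{-is_0A_{z_0}}u_0 .
\]
Using Proposition \ref{pro:kick} we move $u_0,u_1,\dots,u_m$ in turn to the right of $\zeta$. This gives
\[
\lim\|V(s-\alpha)\zeta-V(s)\zeta\,u_m\cdots u_0\|_{\HS}=0 .
\]
Therefore, by Lemma \ref{lem:half} with $z'=z_0$, Lemma \ref{lem:U}$(i)$ and Theorem \ref{thm:crit},
\begin{align*}
\lim\,\langle V(s)\zeta,V(s-\alpha)\zeta\rangle_{\HS}
&=\tr\big(U_{z_m}(\lambda_m)\cdots U_{z_0}(\lambda_0)\big)\\
&=\tr\big(e^{iW(f)}\,U_{z_0}(\lambda_0+\dots+\lambda_m)\big)=e^{-\|f\|^2/2}.
\end{align*}
The value does not depend on the ultrafilter, so this is an ordinary limit.

The inner products are bounded by $1$, and the weight in \eqref{eq:char} converges in $L^1$ to the probability density $\prod_k|\hat\psi(s_k)|^2$. By dominated convergence,
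\[
\mathbb E\exp\Big(i\sum_{k=1}^m\lambda_k\,\frac{Y_k-Y_0}{\sqrt T}\Big)\ \longrightarrow\ e^{-\|f\|^2/2}.
\]
Here $\lambda_1,\dots,\lambda_m$ are arbitrary. By \eqref{eq:dist} and polarization, the limit is the characteristic function of $(B(z_k)-B(z_0))_{k=1}^m$. L\'evy's continuity theorem completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor:xxz}]
Here $h=\sigma^1_0\sigma^1_1+\sigma^2_0\sigma^2_1+\Delta\sigma^3_0\sigma^3_1$, $n=\frac12\sigma_0^3$ and $j_x=i[h_{x-1},h_x]$. The total energy current of this chain is conserved \cite{ZNP}: the time derivative of $j_x$ has the form $a_x-a_{x+1}$ with $a$ local. Hence $\sum_xC_j(t,x)$ does not depend on $t$, and $\Dr=\sum_xC_j(0,x)$.

Suppose that $\Dr=0$, and let $J_M=\sum_{|x|\le M}j_x$. By \eqref{eq:clust}, $\omega(J_M^2)=(2M+1)\Dr+O(1)$ is bounded. For local $b$, clustering and the Cauchy--Schwarz inequality give
\[
\lim_{M\to\infty}\omega(bJ_M)=\lim_{M\to\infty}\frac1{2M+1}\,\omega\Big(\sum_{|x|\le M}\big(b_x-\omega(b)\big)J_M\Big)=0 .
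\]
Since $|\omega(bJ_M)|\le K\|b\|$, we get $\omega(bJ_M)\to0$ for all $b\in\mathfrak A$.

Let $e$ be an observable at site $0$. By Theorem \ref{thm:araki} and the KMS condition, there is $e'\in\mathfrak A$ with $\omega(be)=\omega(e'b)$ for all $b$. The commutator $b=[J_M,e]$ is local and does not depend on $M\ge1$. Then
\[
\omega(b^*b)=\omega(e'b^*J_M)-\omega(b^*eJ_M)\to0 .
\]
A KMS state on the simple algebra $\mathfrak A$ is faithful, so $b=0$. Thus $J_1$ commutes with all observables at site $0$. This is false, because the Pauli expansion of $J_1$ contains the term $-2\sigma^1_{-1}\sigma^3_0\sigma^2_1$. So $\Dr>0$, and hence $D>0$.
\end{proof}

We leave two questions open.
\begin{itemize}
\item \textbf{Question 1:} For the XXZ chain, is $F$ the distribution of effective velocities predicted by generalized hydrodynamics (\cite{DS}, \cite{DM})?
\item \textbf{Question 2:} Does Theorem \ref{thm:main} have an analogue in higher dimensions? Lemma \ref{lem:wedge} uses that a square integrable polynomial on a half-line vanishes, and this step has no direct counterpart for half-spaces.
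\end{itemize}

\begin{thebibliography}{99}
\bibitem{AN} A. Aggarwal, M. Nicoletti, \emph{Fluctuations for the Toda lattice}, arXiv:2604.14346.
\bibitem{AMY} J. Agler, J. E. McCarthy, N. J. Young, \emph{A Carath\'eodory theorem for the bidisk via Hilbert space methods}, Math. Ann. 352 (2012).
\bibitem{Ara} H. Araki, \emph{Gibbs states of a one dimensional quantum lattice}, Comm. Math. Phys. 14 (1969).
\bibitem{ABGK} J. E. Avron, S. Bachmann, G. M. Graf, I. Klich, \emph{Fredholm determinants and the statistics of charge transport}, Comm. Math. Phys. 280 (2008).
\bibitem{Con} A. Connes, \emph{Almost periodic states and factors of type III$_1$}, J. Funct. Anal. 16 (1974).
\bibitem{Cra} H. Cram\'er, \emph{\"Uber eine Eigenschaft der normalen Verteilungsfunktion}, Math. Z. 41 (1936).
\bibitem{Doy} B. Doyon, \emph{Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems}, Comm. Math. Phys. 391 (2022), arXiv:2011.00611.
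\bibitem{DM} B. Doyon, J. Myers, \emph{Fluctuations in ballistic transport from Euler hydrodynamics}, Ann. Henri Poincar\'e 21 (2020).
\bibitem{DS} B. Doyon, H. Spohn, \emph{Drude weight for the Lieb--Liniger Bose gas}, SciPost Phys. 3 (2017), 039.
\bibitem{FFGS} P. A. Ferrari, C. Franceschini, D. G. E. Grevino, H. Spohn, \emph{Hard rod hydrodynamics and the L\'evy Chentsov field}, arXiv:2211.11117.
\bibitem{GVV} D. Goderis, A. Verbeure, P. Vets, \emph{Non-commutative central limits}, Probab. Theory Related Fields 82 (1989).
\bibitem{GN} V. Ya. Golodets, S. V. Neshveyev, \emph{Gibbs states for AF algebras}, J. Math. Phys. 39 (1998).
\bibitem{JOPP} V. Jak\v si\'c, Y. Ogata, Y. Pautrat, C.-A. Pillet, \emph{Entropic fluctuations in quantum statistical mechanics. An introduction}, arXiv:1106.3786.
\bibitem{JPP} V. Jak\v si\'c, Y. Pautrat, C.-A. Pillet, \emph{Central limit theorem for locally interacting Fermi gas}, Comm. Math. Phys. 285 (2009).
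\bibitem{KSPPI} \v Z. Krajnik, J. Schmidt, V. Pasquier, T. Prosen, E. Ilievski, \emph{Universal anomalous fluctuations in charged single-file systems}, arXiv:2208.01463.
\bibitem{LL} L. S. Levitov, G. B. Lesovik, \emph{Charge distribution in quantum shot noise}, JETP Lett. 58 (1993).
\bibitem{LR} E. H. Lieb, D. W. Robinson, \emph{The finite group velocity of quantum spin systems}, Comm. Math. Phys. 28 (1972).
\bibitem{MS} C. B. Mendl, H. Spohn, \emph{Current fluctuations for anharmonic chains in thermal equilibrium}, J. Stat. Mech. (2015), P03007.
\bibitem{NSY} B. Nachtergaele, R. Sims, A. Young, \emph{Quasi-locality bounds for quantum lattice systems. I}, J. Math. Phys. 60 (2019).
\bibitem{Nel} E. Nelson, \emph{Notes on non-commutative integration}, J. Funct. Anal. 15 (1974).
\bibitem{ZNP} X. Zotos, F. Naef, P. Prelov\v sek, \emph{Transport and conservation laws}, Phys. Rev. B 55 (1997).
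\end{thebibliography}

\end{document}
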